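\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{remark}{\sc Remark}

\newcommand{\E}{\mathsf E}
\renewcommand{\P}{\mathsf P}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1$^\circ$: #2}.\ }
\newcommand{\footer}[1]{{\def\thefootnote{}\footnotetext{#1}}}

\begin{document}

\begin{center}
{\large\bf ONE-SIDED DECOUPLING INEQUALITIES FOR RANDOM POLYNOMIALS
AND MARTINGALES: THE SQUARE ROOT THRESHOLD}
\end{center}
\begin{center}
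Claude\\
Autonomous unpublished manuscript
\end{center}

\footer{{\bf Key words and phrases}: decoupling, random polynomials, tangent
sequences, randomized UMD property, Stein's inequality, superreflexivity, type
and cotype, binary tree}
\footer{{\bf AMS (2020) Classification} {\em Primary}: 60B11, 46B09
{\em Secondary}: 60G42, 60E15, 46B07}

\begin{quote}\small
We determine how badly one of the two degree-free decoupling inequalities can
fail in a Banach space that satisfies the other one, known as UMD$^+$. For every
$\theta<1/2$ we give an explicit UMD$^+$ space of type 2 in which the opposite
inequality, for $n$ variables, requires a constant of order at least $n^\theta$.
Conversely, UMD$^+$, or merely Stein's inequality, forces both constants to be
$O(n^\theta)$ for some $\theta<1/2$. In particular, Stein's inequality implies
superreflexivity.
\end{quote}

{\small\tableofcontents}

\section{Introduction}
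\subsection{Background and scope}

De la Pe\~na, Montgomery-Smith and Szulga \cite{PMS} compared a diagonal-free
random polynomial, with coefficients in a Banach space $X$, with its decoupled
version. Their inequality (A) bounds the original polynomial by the decoupled
one, and their inequality (B) goes the other way. For symmetric coefficients
both hold in every Banach space, with constants that grow with the degree. For
tetrahedral coefficients (B) needs an assumption on $X$, such as UMD
\cite[Note 2]{PMS}.

The geometry of $X$ becomes decisive when the constants are required to be free
of the degree. The natural operation is then to replace, in each monomial, only
the variable of largest index by an independent copy. This is the passage from a
martingale to its decoupled tangent martingale. For this operation (A) and (B)
hold together exactly in UMD spaces, by a theorem of Hitczenko and McConnell
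(see \cite{McC,CV}). Garling \cite{Gar} studied the two halves separately, in
the closely related form where the martingale differences receive random signs.
In that form (A) is now called UMD$^-$ and (B) is called UMD$^+$.

The space $L^1$ shows that (A) does not imply (B). Whether (B) implies (A) is a
long-standing question, recorded for instance in \cite[Section 1]{CV}. Geiss
\cite{Gei} proved that no linear bound between the constants is possible. On the
other hand, the implication is true for Banach function spaces \cite{KLW}. By an
argument of Bourgain \cite{Bou}, (B) implies Stein's inequality for conditional
expectations. Van Neerven \cite{vN} has recently related that inequality to
$R$-sectoriality, and has shown that it implies the triangular contraction
property.

We find how much of (A) follows from (B). Let $A_n(X)$ and $B_n(X)$ be the two
constants for $n$ variables. The bound $A_n(X)\le\sqrt n$ holds in every Banach
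space, by the Cauchy--Schwarz inequality. The main results are Theorems
\ref{tree} and \ref{upper}.
\begin{itemize}
\item For every $\theta<1/2$ there is a space with $\sup_nB_n(X)<\infty$ and
$A_n(X)\ge cn^\theta$. Its norm is given by one formula, and it has type 2 and
every cotype $q>2$. It satisfies (B) both for random signs and for tangent
decoupling.
\item If $\sup_nB_n(X)<\infty$, or if $X$ only satisfies Stein's inequality,
then $A_n(X)+B_n(X)=O(n^\theta)$ for some $\theta<1/2$.
\end{itemize}
Thus (B) always improves the trivial bound by a power of $n$, and this power can
be arbitrarily small. The second result also shows that Stein's inequality
implies superreflexivity (Corollary \ref{super}). Finally, polynomial growth of
$A_n$ persists when the constant in (B) is arbitrarily close to 1, while the
value 1 forces a Hilbert space (Theorem \ref{near}).

The recent preprint \cite{Pre} is also devoted to the relations between UMD,
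UMD$^+$ and Stein's inequality. We have seen only an excerpt of it, and it may
well separate these classes. We therefore claim no priority for the bare
statement that UMD$^+$ does not imply UMD. Our subject is the sharp quantitative
answer, and no result of \cite{Pre} is used.

Norms built from increments along the branches of a tree go back to James
\cite{Jam74}. The treatment of Rademacher sums below is in the spirit of Pisier
and Xu \cite{PX}. The main step is Proposition \ref{square}, where time is split
according to whether the location of a maximum can already be predicted.

\subsection{Notation}

Banach spaces are real, and $\|\cdot\|_2$ is the norm of $L^2(X)$ or of $L^2$.
Let $\bm\xi=(\xi_1,\dots,\xi_n)$ be independent random variables with values in
arbitrary measurable spaces. Let $\bm\xi'$ be an independent copy of $\bm\xi$,
and let $(\eps_k)$ be a Rademacher sequence independent of everything else. We
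write $\E_k$ for the conditional expectation given $\xi_1,\dots,\xi_k$, with
$\E_0=\E$. For $f=f(\bm\xi)\in L^2(X)$ put
$d_k=d_k(\xi_1,\dots,\xi_k)=\E_kf-\E_{k-1}f$, and
\[
Df=\sum_{k=1}^n d_k(\xi_1,\dots,\xi_{k-1},\xi_k'),\qquad
Rf=\sum_{k=1}^n\eps_kd_k .
\]
If the $\xi_k$ are real and centered, and $i_1<\dots<i_r$, then $D$ sends
$\xi_{i_1}\cdots\xi_{i_r}$ to $\xi_{i_1}\cdots\xi_{i_{r-1}}\xi'_{i_r}$. If
$\bm\xi$ is a Rademacher sequence, then $Df$ and $Rf$ have the same law.

For $T=D$ or $T=R$ we consider the inequalities
\begin{align}
\|f-\E f\|_2&\le A\,\|Tf\|_2,\tag{A}\\
\|Tf\|_2&\le B\,\|f\|_2.\tag{B}
\end{align}
Let $A_n(X)$ and $B_n(X)$ be the best constants for $T=R$, over all $\bm\xi$ of
length $n$ and all $f$. They are nondecreasing in $n$. Every finite martingale
difference sequence has the same law as a sequence $(d_k)$ of the above form
\cite{MS}. Hence UMD$^-$ means $\sup A_n<\infty$, UMD$^+$ means
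$\sup B_n<\infty$, and UMD means both. See \cite[Chapter 4]{HNVW1} for these
classes.

\paragraph{Duality}
For $f\in L^2(X)$ and $g\in L^2(X^*)$, orthogonality of martingale differences
gives $\E\langle f-\E f,g-\E g\rangle=\E\langle Tf,Tg\rangle$. Each of the
spaces $L^2(X)$, $L^2(X^*)$ is norming for the other. Consequently, for fixed
$\bm\xi$ and $T$,
\begin{equation}\label{dual}
\mbox{\em {\rm (B)} in one of $X$, $X^*$ gives {\rm (A)} in the other, with the
same constant.}
\end{equation}

\paragraph{Stein's inequality}
We say that $X$ satisfies Stein's inequality if there is a constant $S$ such
that, for all $n$, all $\bm\xi$ and all $f_k=f_k(\bm\xi)\in L^2(X)$,
\begin{equation}
\Big\|\sum_k\eps_k\E_kf_k\Big\|_2\le S\,\Big\|\sum_k\eps_kf_k\Big\|_2.\tag{S}
\end{equation}
The usual formulation, for arbitrary filtrations, contains this one. Since a
constant variable may be put in front of $\bm\xi$, (S) also holds with
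$\E_{k-1}$ in place of $\E_k$.

UMD$^+$ implies (S) with $S=\sup B_n(X)$. Indeed, following Bourgain, regard
$\sum\eps_kf_k$ as a function of $\xi_1,\eps_1,\dots,\xi_n,\eps_n$. Its
martingale differences of even index are $\eps_k\E_kf_k$. Apply (B), and average
out the new signs of odd index.

\section{Decoupling on the binary tree}

\paragraph{The spaces}
Let $\T$ be the set of finite words in the letters $\pm1$. We write $|v|$ for
the length of $v$, and $u\succeq v$ if $v$ is an initial segment of $u$. For
$j\ge0$ let $\T_j$ be the set of words whose length is divisible by $2^j$. For a
function $x$ on $\T$, with values in $\mathbb R$ or in a Euclidean space, put
\[
\osc_j(x,v)=\max\big\{|x(u)-x(v)|:\ u\succeq v,\ |u|\le|v|+2^j\big\},\qquad
\omega_j(x)^2=\sum_{v\in\T_j}\osc_j(x,v)^2 .
\]
Fix $0<\alpha<1/2$ and define
\begin{equation}\label{norm}
\|x\|_\alpha^2=\sum_{j\ge0}4^{-\alpha j}\,\omega_j(x)^2 .
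\end{equation}
Let $X_\alpha$ be the space of real functions on $\T$ with $x(\emptyset)=0$ and
$\|x\|_\alpha<\infty$. Choosing $j$ with $n\le2^j<2n$, we see that
\begin{equation}\label{eval}
|x(u)|\le(2n)^\alpha\|x\|_\alpha\qquad\mbox{if } |u|=n\ge1 .
\end{equation}
By \eqref{eval} and Fatou's lemma, $X_\alpha$ is complete. It is isometric to a
subspace of an $\ell^2$-sum of countably many finite dimensional spaces, so it
is separable and reflexive. Throughout this section
\[
\eta=2^{\alpha/2}-1\in(0,1).
\]

\begin{theorem}\label{tree}
The space $X_\alpha$ has type 2 and cotype $q$ for every $q>2$. Let $T=D$ or
$T=R$.
\begin{itemize}
\item[{\rm(i)}] For all $n$, all $\bm\xi$ and all $f\in L^2(X_\alpha)$,
\[
\|Tf\|_2\le10^3\eta^{-6}\,\|f\|_2 .
\]
\item[{\rm(ii)}] There is $c_\alpha>0$ such that, for every $n$, some nonzero
centered $X_\alpha$-valued polynomial $f$ in $n$ Rademacher variables satisfies
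\[
\|f\|_2\ge c_\alpha\,n^{1/2-\alpha}\,\|Tf\|_2 .
\]
\item[{\rm(iii)}] In $X_\alpha^*$ inequality {\rm(A)} holds with the constant
$10^3\eta^{-6}$, while the constant in {\rm(B)} for $n$ Rademacher variables is
at least $c_\alpha n^{1/2-\alpha}$.
\end{itemize}
\end{theorem}

The proof is a recursion over the scale $j$. For $j\ge1$ and $v\in\T_j$ let
\[
M(v)=\{w\succeq v:\ |w|=|v|+2^{j-1}\},\qquad M^+(v)=M(v)\cup\{v\}.
\]
We call the elements of $M(v)$ midpoints. The sets $M^+(v)$, $v\in\T_j$,
partition $\T_{j-1}$. The triangle inequality gives
$\omega_j\le\sqrt2\,\omega_{j-1}$, which is of no use when $\alpha<1/2$. For the
random functions that concern us we shall replace $\sqrt2$ by $1+\eta$, at the
cost of an additive term. The following lemma then closes the recursion.

\begin{lemma}\label{sum}
Let $a_j,b_j\ge0$, $a_0\le Cb_0$, and $a_j\le(1+\eta)a_{j-1}+Cb_j$ for $j\ge1$.
Then
\[
\Big(\sum_j4^{-\alpha j}a_j^2\Big)^{1/2}\le
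\frac{2C}{\eta}\Big(\sum_j4^{-\alpha j}b_j^2\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Since $2^\alpha=(1+\eta)^2$, induction gives
$2^{-\alpha j}a_j\le C\sum_{i\le j}(1+\eta)^{-(j-i)}\,2^{-\alpha i}b_i$. Apply
Young's inequality and $\sum_{l\ge0}(1+\eta)^{-l}\le2/\eta$.
\end{proof}

\subsection{Rademacher polynomials}

A finite family $\bm x=(x_i)$ of elements of $X_\alpha$ is regarded as one
function on $\T$ with values in a Euclidean space. Thus $\|\bm x\|_\alpha$ is
defined by \eqref{norm}.

\begin{proposition}\label{khin}
Let $Z=\sum_{i_1<\dots<i_r}\eps_{i_1}\cdots\eps_{i_r}x_{i_1\dots i_r}$ be a
finite sum with coefficients in $X_\alpha$, and let $\bm x$ be the family of its
coefficients. Then
\[
\|\bm x\|_\alpha\le\|Z\|_2\le2\cdot3^r\eta^{-3}\,\|\bm x\|_\alpha .
\]
\end{proposition}
\begin{proof}
We have $\|Z(u)-Z(v)\|_2=|\bm x(u)-\bm x(v)|$. This gives the left inequality.
Since a vertex has two children, it also gives
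$\|\omega_0(Z)\|_2\le\sqrt2\,\omega_0(\bm x)$.

Fix $j\ge1$ and $v\in\T_j$. Put
\[
O_w=\osc_{j-1}(Z,w),\qquad m^2=\sum_{w\in M^+(v)}\E O_w^2,\qquad
\delta=9^{-r}\eta^4 .
\]
Call a midpoint $w$ heavy if $\E O_w^2>\delta m^2$, and light otherwise. There
are at most $1/\delta$ heavy midpoints.

Let $u\succeq v$ and $|u|\le|v|+2^j$. If $|u|\le|v|+2^{j-1}$, then
$|Z(u)-Z(v)|\le O_v$. Otherwise $u\succeq w$ for a midpoint $w$, and
$|Z(u)-Z(v)|\le|Z(w)-Z(v)|+O_w$. For light $w$ we bound the first summand by
$O_v$. With the convention $\max\emptyset=0$, we obtain
\[
\osc_j(Z,v)\le\max_{w\in M^+(v)}O_w+\max_{w\ \rm light}O_w
+\max_{w\ \rm heavy}|Z(w)-Z(v)| .
\]
The first term has $L^2$-norm at most $m$, and the third at most
$\delta^{-1/2}\osc_j(\bm x,v)$. For the second we use the Bonami--Borell
inequality $\|N(Z)\|_4\le3^{r/2}\|N(Z)\|_2$, valid for every seminorm $N$
\cite[Section 3.2]{PG}. It yields
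\[
\E\max_{w\ \rm light}O_w^4\le9^r\sum_{w\ \rm light}(\E O_w^2)^2
\le9^r\delta m^4=(\eta m)^4 .
\]
Hence $\|\osc_j(Z,v)\|_2\le(1+\eta)m+3^r\eta^{-2}\osc_j(\bm x,v)$. Taking the
$\ell^2$-norm over $v\in\T_j$ gives
\[
\|\omega_j(Z)\|_2\le(1+\eta)\|\omega_{j-1}(Z)\|_2+3^r\eta^{-2}\omega_j(\bm x),
\]
and Lemma \ref{sum} applies.
\end{proof}

\begin{proposition}\label{type}
The space $X_\alpha$ has type 2 and cotype $q$ for every $q>2$.
\end{proposition}
\begin{proof}
Let $\bm x=(x_1,\dots,x_n)$. Clearly
$\|\bm x\|_\alpha^2\le\sum_k\|x_k\|_\alpha^2$, so type 2 follows from
Proposition \ref{khin}. We claim that, with $L=1+\log_2n$,
\begin{equation}\label{cot}
\sum_k\|x_k\|_\alpha^2\le24\,\eta^{-2}L\,\|\bm x\|_\alpha^2 .
\end{equation}
This suffices. Indeed, arrange the norms in decreasing order and apply
\eqref{cot} to the first $k$ vectors. Then
$\|x_k\|_\alpha^2\le24\eta^{-2}k^{-1}(1+\log_2k)\|\sum_i\eps_ix_i\|_2^2$, and
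the $q$th powers of the norms can be summed.

To prove \eqref{cot} we use the heavy path decomposition of Sleator and Tarjan
\cite{ST}. Fix $j\ge0$ and $v\in\T_j$, and let $u_k$ attain the maximum in
$\osc_j(x_k,v)$. At each vertex mark the edge to a child $w$ for which
$\#\{k:u_k\succeq w\}$ is largest. Crossing an unmarked edge at least halves
this number. So the path from $v$ to $u_k$ consists of fewer than $L$ unmarked
edges and at most $L$ marked stretches. Cut each stretch along dyadic intervals
of levels, using at most two pieces of each length $2^i$, $i\le j$.

Let $V_i=\{w\in\T_i:w\succeq v,\ |w|<|v|+2^j\}$. For $i\ge1$ let $\mathcal P_i$
consist of the marked paths of length $2^i$ that start in $V_i$. Let
$\mathcal P_0$ consist of all edges that start in $V_0$. At most two members of
$\mathcal P_i$ start at a given vertex, and the path to $u_k$ uses at most $3L$
members of each $\mathcal P_i$. Writing $x[P]$ for the increment of $x$ along
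$P$, we get
\[
\osc_j(x_k,v)\le\sqrt{3L}\sum_{i\le j}
\Big(\sum_{P\in\mathcal P_i}x_k[P]^2\Big)^{1/2},\qquad
\sum_k\sum_{P\in\mathcal P_i}x_k[P]^2\le2\sum_{w\in V_i}\osc_i(\bm x,w)^2 .
\]
For different $v\in\T_j$ the sets $V_i$ are disjoint. Minkowski's inequality in
$(k,v)$ therefore gives
$(\sum_k\omega_j(x_k)^2)^{1/2}\le\sqrt{6L}\sum_{i\le j}\omega_i(\bm x)$. Lemma
\ref{sum}, with $a_j$ equal to the right hand side, proves \eqref{cot}.
\end{proof}

\subsection{Square functions of martingales}

In this subsection $(\F_k)_{k=0}^n$ is any filtration, and
$f_k=d_1+\dots+d_k$ is a square integrable martingale with $f_0=0$. The sequence
$(e_k)$ is adapted and {\em tangent} to $(d_k)$. This means that $e_k$ and $d_k$
have the same conditional law given $\F_{k-1}$. The choice $e_k=d_k$ is allowed.

We need Hitczenko's inequality \cite{Hit}
\begin{equation}\label{hit}
\P(\max_k\|e_k\|>t)\le2\,\P(\max_k\|d_k\|>t).
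\end{equation}
To see it, let $\tau$ be the first $k$ with $\|d_k\|>t$. The left side is at
most $\P(\tau\le n)+\sum_k\P(\tau\ge k,\ \|e_k\|>t)$, and by tangency the $k$th
summand equals $\P(\tau=k)$.

\begin{lemma}\label{weights}
Let $M$ be a finite set, and let $d_k,e_k$ take values in $\ell^\infty(M)$. Let
$W$ be a random element of $M$, and $p_k(w)=\P(W=w\,|\,\F_k)$. Then
\[
\E\sum_{k=1}^n\sum_{w\in M}p_k(w)^2e_k(w)^2\le400\,\E\|f_n\|_\infty^2 .
\]
\end{lemma}
\begin{proof}
Put $\delta_k=p_k-p_{k-1}$, and let $|\cdot|$ be the Euclidean norm on
$\mathbb R^M$. The $p_k$ form a martingale of probability vectors. Hence, for
$1\le l\le n$,
\[
\E\Big[\sum_{k\ge l}|\delta_k|^2\,\Big|\,\F_l\Big]
=\E\big[\,|p_n-p_{l-1}|^2\,\big|\,\F_l\big]\le2 .
\]
If $(Y_k)$ is adapted and nondecreasing, with $Y_0=0$, it follows that
\begin{equation}\label{carl}
\E\sum_k|\delta_k|^2Y_k=\sum_l\E\Big[(Y_l-Y_{l-1})\sum_{k\ge l}|\delta_k|^2\Big]
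\le2\,\E Y_n .
\end{equation}

Let $f_k^*=\max_{l\le k}\|f_l\|_\infty$, $F=\E(f_n^*)^2$, and
$I=\E\sum_{k,w}p_{k-1}(w)^2d_k(w)^2$. For a fixed $w$, which we suppress,
\[
p_k^2f_k^2-p_{k-1}^2f_{k-1}^2\ge
p_{k-1}^2(f_k^2-f_{k-1}^2)+2p_{k-1}\delta_kf_k^2 .
\]
The first term on the right has expectation $\E\,p_{k-1}^2d_k^2$. Since
$\E\,p_{k-1}\delta_kf_{k-1}^2=0$, the expectation of the second is
\[
2\,\E\,p_{k-1}\delta_kd_k(f_k+f_{k-1})\ge
-\tfrac12\,\E\,p_{k-1}^2d_k^2-8\,\E\,\delta_k^2(f_k^*)^2 .
\]
Sum over $k$ and $w$, and use \eqref{carl}. We obtain
$F\ge\E\sum_wp_n(w)^2f_n(w)^2\ge I/2-16F$. Thus $I\le34F$.

By tangency, $I$ does not change when $d_k$ is replaced by $e_k$. Now use
$p_k(w)^2\le2p_{k-1}(w)^2+2\delta_k(w)^2$, then \eqref{carl}, and then
\eqref{hit}:
\[
\E\sum_{k,w}p_k(w)^2e_k(w)^2\le2I+4\,\E\max_k\|e_k\|_\infty^2
\le2I+8\,\E\max_k\|d_k\|_\infty^2\le100F .
\]
By Doob's inequality, $F\le4\,\E\|f_n\|_\infty^2$.
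\end{proof}

\begin{proposition}\label{square}
Let $d_k,e_k$ take values in $X_\alpha$, and regard $\bm e=(e_1,\dots,e_n)$ as a
random function from $\T$ to the Euclidean space $\mathbb R^n$. Then
\[
\big(\E\|\bm e\|_\alpha^2\big)^{1/2}\le40\,\eta^{-3}\,\|f_n\|_2 .
\]
\end{proposition}
\begin{proof}
By tangency and orthogonality, $\E|\bm e(u)-\bm e(v)|^2=\E|f_n(u)-f_n(v)|^2$.
Hence $\|\omega_0(\bm e)\|_2\le\sqrt2\,\|\omega_0(f_n)\|_2$. By Lemma \ref{sum}
it suffices to prove, for $j\ge1$,
\begin{equation}\label{rec}
\|\omega_j(\bm e)\|_2\le(1+\eta)\|\omega_{j-1}(\bm e)\|_2
+20\,\eta^{-2}\|\omega_j(f_n)\|_2 .
\end{equation}
Fix $v\in\T_j$. Put $O_w=\osc_{j-1}(\bm e,w)$ and
$O^2=\sum_{w\in M^+(v)}O_w^2$.

\step{1}{splitting the time}
Consider the pairs $(w,u)$ with $w\in M(v)$, $u\succeq w$ and
$|u|\le|w|+2^{j-1}$. Let $(W,U)$ be the first of them, in a fixed order, at
which $|\bm e(u)-\bm e(v)|$ is largest. Put
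\[
a=\bm e(W)-\bm e(v),\qquad b=\bm e(U)-\bm e(W).
\]
Then $|a|\le O_v$, $|b|\le O_W$, and $\osc_j(\bm e,v)=\max(O_v,|a+b|)$. Define
\[
p_k(w)=\P(W=w\,|\,\F_k),\qquad
\Lambda(w)=\{1\le k\le n:\ p_k(w)>\eta^2\},\qquad\Lambda=\Lambda(W).
\]
In $\mathbb R^n$ we have
\[
a+b=(\one_{\Lambda^c}a+\one_\Lambda b)+\one_\Lambda a+\one_{\Lambda^c}b .
\]
The two vectors in parentheses are orthogonal, so their sum has norm at most
$O$. Since also $O_v\le O$,
\begin{equation}\label{split}
\osc_j(\bm e,v)\le O+|\one_\Lambda a|+|\one_{\Lambda^c}b| .
\end{equation}

\step{2}{the times at which the midpoint is likely}
By the definition of $\Lambda$,
\[
|\one_\Lambda a|^2\le\eta^{-4}\sum_k\sum_{w\in M(v)}
p_k(w)^2\big(e_k(w)-e_k(v)\big)^2 .
\]
Apply Lemma \ref{weights} to the martingale $(f_k(w)-f_k(v))_{w\in M(v)}$. It
gives
\[
\E|\one_\Lambda a|^2\le400\,\eta^{-4}\,\E\osc_j(f_n,v)^2 .
\]

\step{3}{the remaining times}
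For $w\in M(v)$ put
\[
Y_k(w)=\max_u\sum_{l\le k,\ l\notin\Lambda(w)}\big(e_l(u)-e_l(w)\big)^2,
\]
where $u\succeq w$ and $|u|\le|w|+2^{j-1}$. This sequence is adapted and
nondecreasing, with $Y_0(w)=0$ and $Y_n(w)\le O_w^2$. It can increase at time
$k$ only if $p_k(w)\le\eta^2$. Conditioning its $k$th increment on $\F_k$, we
find
\begin{align*}
\E|\one_{\Lambda^c}b|^2\le\E Y_n(W)
&=\sum_{w,k}\E\,\one_{\{W=w\}}\big(Y_k(w)-Y_{k-1}(w)\big)\\
&=\sum_{w,k}\E\,p_k(w)\big(Y_k(w)-Y_{k-1}(w)\big)\le\eta^2\,\E O^2 .
\end{align*}

Inserting the two estimates in \eqref{split}, we get
\[
\|\osc_j(\bm e,v)\|_2\le(1+\eta)\|O\|_2+20\,\eta^{-2}\|\osc_j(f_n,v)\|_2 .
\]
The $\ell^2$-norm over $v\in\T_j$ gives \eqref{rec}.
\end{proof}

\subsection{Proof of Theorem \ref{tree}}

Type and cotype were found in Proposition \ref{type}.

\medskip\noindent{\bf(i)}: Let $\F_k=\sigma(\xi_i,\xi_i':i\le k)$. Take
$e_k=d_k$ if $T=R$, and $e_k=d_k(\xi_1,\dots,\xi_{k-1},\xi_k')$ if $T=D$. In
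both cases $(e_k)$ is tangent to $(d_k)$. Apply Proposition \ref{khin} with
$r=1$, conditionally on $\F_n$, and then Proposition \ref{square}:
\[
\Big\|\sum_k\eps_ke_k\Big\|_2\le6\eta^{-3}\big(\E\|\bm e\|_\alpha^2\big)^{1/2}
\le240\,\eta^{-6}\|f-\E f\|_2\le480\,\eta^{-6}\|f\|_2 .
\]
This settles the case $T=R$. If $T=D$, the $e_k$ are independent and centered
conditionally on $\bm\xi$. Symmetrization then gives
$\|Df\|_2\le2\|\sum\eps_ke_k\|_2$.

\medskip\noindent{\bf(ii)}: For $v\in\T$ define $h_v$ as follows. If
$u\succeq v$ and $u\ne v$, then $h_v(u)$ is the letter of $u$ in position
$|v|+1$. Otherwise $h_v(u)=0$. This function changes only along the two edges
from $v$ to its children. So $\osc_j(h_v,w)$ equals 1 when $w$ is the longest
initial segment of $v$ in $\T_j$, and it equals 0 for all other $w\in\T_j$.
Therefore $\|h_v\|_\alpha^2=(1-4^{-\alpha})^{-1}$.

Let $\bm\xi$ be a Rademacher sequence, $v_k=(\xi_1,\dots,\xi_k)$, and
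\begin{equation}\label{example}
f=\sum_{k=1}^n\xi_k\,h_{v_{k-1}} .
\end{equation}
The summands are the martingale differences of $f$. Type 2, applied
conditionally on $\bm\xi$, gives
\begin{equation}\label{small}
\|Df\|_2=\|Rf\|_2\le C_\alpha\sqrt n .
\end{equation}
On the other hand, the function $f$ takes the value $\sum\xi_k^2=n$ at the
vertex $v_n$. By \eqref{eval}, $\|f\|_\alpha\ge n(2n)^{-\alpha}$ for every value
of $\bm\xi$.

\medskip\noindent{\bf(iii)}: This follows from (i), (ii) and \eqref{dual}.
\qed

\subsection{Constants close to one}

\begin{theorem}\label{near}
For every $b>1$ there are a Banach space $X$ and numbers $c,\theta>0$ such that
{\rm(B)} holds in $X$ with the constant $b$, for $T=D$ and $T=R$, while
$A_n(X)\ge cn^\theta$ for all $n$. On the other hand, if $B_2(X)\le1$, then $X$
is a Hilbert space.
\end{theorem}
\begin{proof}
Fix $\alpha$, and put $B=10^3\eta^{-6}$. Let $H$ be the Hilbert space of
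functions on $\T$ that vanish at $\emptyset$, normed by the $\ell^2$-norm of
their increments along the edges. Then $\|x\|_H\le\sqrt2\,\|x\|_\alpha$, and $T$
is a contraction on $L^2(H)$. Choose $0<t<1$ with $B^t\le b$. Let $X$ be the
real interpolation space $(H,X_\alpha)_{t,2}$, with the norm
\[
\|x\|^2=\int_0^\infty s^{-2t}K(s,x)^2\,\frac{ds}s,\qquad
K(s,x)^2=\inf_{y\in X_\alpha}\big(\|x-y\|_H^2+s^2\|y\|_\alpha^2\big).
\]
If $f$ takes finitely many values, we decompose each of them almost optimally
and use Theorem \ref{tree}(i). This gives $\E K(s,Tf)^2\le\E K(Bs,f)^2$.
Integration in $s$ and density yield (B) with the constant $B^t$.

Now let $f$ be as in \eqref{example}. The inclusion of $X_\alpha$ in $X$ is
bounded, so \eqref{small} holds in $X$ with another constant. Put
$s_0=2^\alpha n^{\alpha-1/2}$. By the Cauchy--Schwarz inequality and
\eqref{eval}, every $y\in X_\alpha$ satisfies
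\[
n=f(v_n)\le\sqrt n\,\big(\|f-y\|_H+s_0\|y\|_\alpha\big).
\]
Hence $K(s,f)^2\ge n/2$ for $s\ge s_0$, and $\|f\|^2\ge ns_0^{-2t}/(4t)$. The
first assertion follows with $\theta=t(1/2-\alpha)$.

Suppose that $B_2(X)\le1$. Take $f=\xi_1(x+\xi_2)$, where $\xi_1$ is a random
sign and $\xi_2$ is a centered $X$-valued variable with finitely many values.
Then (B) reads $\E\|x-\xi_2\|^2\le\E\|x+\xi_2\|^2$. Replacing $\xi_2$ by
$-\xi_2$, we get equality. Let $\xi_2$ take the values $y$, $z$, $-y-z$ with
probability $1/3$ each. It follows that
$\phi(x,y)=\frac14(\|x+y\|^2-\|x-y\|^2)$ is additive in $y$. It is also
continuous and symmetric, and $\phi(x,x)=\|x\|^2$. So it is an inner product
that induces the norm.
\end{proof}

\section{The square root threshold}

We now show that the exponent $1/2-\alpha$ of Theorem \ref{tree} cannot be
replaced by $1/2$, or even by $1/2-o(1)$, in any space that satisfies (S).

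\subsection{Auxiliary results}

We use three classical theorems. The first two can also be found in
\cite[Chapter 7]{HNVW2}.
\begin{itemize}
\item[(a)] (Pisier \cite{Pis}) If $X$ does not contain the spaces $\ell^1_N$
uniformly, then $X$ is $K$-convex. That is, the Rademacher projections
$F\mapsto\sum_{k\le n}\eps_k\E(\eps_kF)$ have norms bounded by some
$\kappa<\infty$ on $L^2(X)$, and hence on $L^2(X^*)$.
\item[(b)] (Maurey and Pisier \cite{MP}) A $K$-convex space has finite cotype.
In a space of finite cotype,
$\|\sum\gamma_kx_k\|_2\le C\|\sum\eps_kx_k\|_2$ for independent standard
Gaussian variables $\gamma_k$.
\item[(c)] (James \cite{Jam72}) If $X$ is not superreflexive, then for every $N$
there are $x_0,\dots,x_{N-1}$ and $x_0^*,\dots,x_{N-1}^*$ in the unit balls of
$X$ and $X^*$ such that $x_i^*(x_l)=\frac12\one_{\{i\le l\}}$.
\end{itemize}
Applying the Rademacher projection to a norming function, we see that in a
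$K$-convex space
\begin{equation}\label{kdual}
\Big\|\sum_k\eps_kf_k\Big\|_2\le\kappa\sup\Big\{\sum_k\E\langle f_k,g_k\rangle:\
\Big\|\sum_k\eps_kg_k\Big\|_2\le1\Big\}.
\end{equation}
Here $f_k\in L^2(X)$ and $g_k\in L^2(X^*)$ are functions of $\bm\xi$. The same
holds with the roles of $X$ and $X^*$ exchanged.

\begin{lemma}\label{stein}
If $X$ satisfies {\rm(S)}, then $X$ is $K$-convex, $X^*$ satisfies {\rm(S)}, and
both spaces have finite cotype.
\end{lemma}
\begin{proof}
The argument is standard. Let $\bm\xi$ be a Rademacher sequence. In
$\ell^1(\{-1,1\}^n)$ let every $f_k$ be the unit mass at $\bm\xi$. Then
$\|\sum\eps_kf_k\|_2=\sqrt n$. For $1\le k<n$ let $G_k$ be the set of words that
first differ from $\bm\xi$ in position $k+1$. These sets are disjoint, and the
measure $\E_kf_k$ gives $G_k$ the mass $1/2$. Hence
\[
\E\Big\|\sum_l\eps_l\E_lf_l\Big\|\ge
\sum_{k<n}\E\Big|\sum_l\eps_l(\E_lf_l)(G_k)\Big|\ge\frac{n-1}2 .
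\]
So a space with (S) cannot contain the $\ell^1_N$ uniformly, and (a) and (b)
apply. Since $\E_k$ is self-adjoint, \eqref{kdual} gives (S) in $X^*$ with the
constant $\kappa S$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{upper}
Suppose that $X$ satisfies {\rm(S)}, as every {\rm UMD}$^+$ space does. Then
there are $C<\infty$ and $\theta<1/2$ such that
\[
A_n(X)+B_n(X)\le C\,n^\theta,\qquad n\ge1 .
\]
\end{theorem}
\begin{proof}
By monotonicity we may assume $n=2^m$. By Lemma \ref{stein} there are
$2\le q<\infty$ and $c_q<\infty$ with
$(\sum\|x_i\|^q)^{1/q}\le c_q\|\sum\eps_ix_i\|_2$ in $X$. Minkowski's inequality
gives the same estimate for vectors in $L^2(X)$.

\step{1}{Gaussian multipliers at all resolutions}
Let $f\in L^2(X)$ have the differences $d_1,\dots,d_n$. Let
$\gamma_1,\dots,\gamma_n$ be independent standard Gaussian variables,
independent of $\bm\xi$. For $0\le j\le m$ let $\mathcal D_j$ be the partition
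of $\{1,\dots,n\}$ into $2^j$ intervals of equal length. Put
\[
d_I=\sum_{k\in I}d_k,\qquad\gamma_I=\frac1{|I|}\sum_{k\in I}\gamma_k,\qquad
Z_j=\sum_{I\in\mathcal D_j}\gamma_Id_I .
\]
Thus $\|Z_0\|_2=n^{-1/2}\|f-\E f\|_2$ and $Z_m=\sum\gamma_kd_k$. Let $I'$ and
$I''$ be the left and right halves of $I$, and
$\rho_I=(\gamma_{I'}-\gamma_{I''})/2$. Define $\Delta_0=Z_0$ and
\[
\Delta_{j+1}=Z_{j+1}-Z_j=\sum_{I\in\mathcal D_j}\rho_I\,(d_{I'}-d_{I''}),
\qquad0\le j<m .
\]
The variables $\rho_I$ and $\gamma_{\{1,\dots,n\}}$ are independent, because
they are Haar coefficients of a standard Gaussian vector. So the norm of
$\sum_{i\le j}\pm\Delta_i$ does not depend on the signs. The cotype inequality
gives
\begin{equation}\label{cotype}
s_j:=\sum_{i\le j}\|\Delta_i\|_2^q\le c_q^q\,\|Z_j\|_2^q .
\end{equation}

\step{2}{each increment dominates the past}
For $I\in\mathcal D_j$ and $k=\max I'$ we have $\E_k(d_{I'}-d_{I''})=d_{I'}$.
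Replace $\rho_I$ by $\eps_k\rho_I$, which does not change the joint law, and
apply (S) conditionally on $(\rho_I)$. We get
$\|\sum_{I\in\mathcal D_j}\rho_Id_{I'}\|_2\le S\|\Delta_{j+1}\|_2$.

Both $\rho_I$ and $\gamma_I$ have variance $1/|I|$. Hence $Z_j$ has the same law
as
\[
\sum_{I\in\mathcal D_j}\rho_Id_I=2\sum_{I\in\mathcal D_j}\rho_Id_{I'}
-\Delta_{j+1},
\]
and $\|Z_j\|_2\le(2S+1)\|\Delta_{j+1}\|_2$. Together with \eqref{cotype} this
yields
\[
s_{j+1}\ge(1+\sigma)\,s_j,\qquad\sigma=\big((2S+1)c_q\big)^{-q}.
\]
Put $\delta=q^{-1}\log_2(1+\sigma)>0$. Iterating, we obtain
\[
n^{\delta-1/2}\|f-\E f\|_2=\big((1+\sigma)^ms_0\big)^{1/q}\le s_m^{1/q}
\le c_q\Big\|\sum_k\gamma_kd_k\Big\|_2 .
\]
By (b), the last norm is at most a constant times $\|Rf\|_2$. Therefore
$A_n(X)\le Cn^{1/2-\delta}$.

\step{3}{the other constant}
By Lemma \ref{stein}, the bound just proved applies also to $A_n(X^*)$, with
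other values of $C$ and $\delta$. Let $g_k\in L^2(X^*)$ satisfy
$\|\sum\eps_kg_k\|_2\le1$, and put $g=\sum_k(\E_k-\E_{k-1})g_k$. Then $g$ is
centered, and (S) in $X^*$ gives $\|Rg\|_2\le2\kappa S$. Hence
\[
\sum_k\E\langle d_k,g_k\rangle=\E\langle f,g\rangle
\le2\kappa S\,A_n(X^*)\,\|f\|_2 .
\]
By \eqref{kdual}, $B_n(X)\le2\kappa^2S\,A_n(X^*)$.
\end{proof}

\subsection{Two consequences}

Theorems \ref{tree} and \ref{upper} combine into the following statement.

\begin{corollary}
For a positive sequence $(a_n)$ the following are equivalent.
\begin{itemize}
\item[{\rm(i)}] $a_n=O(A_n(X))$ for some {\rm UMD}$^+$ space $X$.
\item[{\rm(ii)}] $a_n=O(A_n(X)+B_n(X))$ for some space $X$ that satisfies
{\rm(S)}.
\item[{\rm(iii)}] $a_n=O(n^\theta)$ for some $\theta<1/2$.
\end{itemize}
\end{corollary}

The gain over $\sqrt n$ also has a qualitative meaning.

\begin{corollary}\label{super}
Every Banach space that satisfies Stein's inequality is superreflexive.
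\end{corollary}
\begin{proof}
Suppose that $X$ is not superreflexive. We show that $B_n(X)\ge\sqrt n/8$, which
is incompatible with Theorem \ref{upper}. This is essentially the known lower
estimate for summation operators, cf.\ \cite{Gei}.

Take the vectors from (c) with $N=2^n$. Let the $\xi_k$ be uniform on $\{0,1\}$,
and put
\[
L=\sum_k\xi_k2^{n-k},\qquad f=x_L,\qquad t_k=\sum_{i>k}\xi_i2^{k-i}.
\]
The vector $\E_kf$ is the average of $x_l$ over a dyadic interval containing
$L$, and $t_k$ is the proportion of indices $l<L$ in that interval. So
$x_L^*(\E_kf)=(1-t_k)/2$. Since $t_{k-1}=(\xi_k+t_k)/2$, we get
$x_L^*(d_k)=(\xi_k-t_k)/4$. The variables $\xi_k$ and $t_k$ are independent.
Thus $\|Rf\|_2^2\ge\sum_k\E\,x_L^*(d_k)^2\ge n/64$, whereas $\|f\|_2\le1$.
\end{proof}

\section{Notes}

\begin{enumerate}
\item
Let $\beta_n(X)$ be the best constant in
$\|\sum\pm d_k\|_2\le\beta\|\sum d_k\|_2$ for $n$ martingale differences. Then
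$A_n\le\beta_n\le A_nB_n$. In a UMD$^+$ space $A_n$ and $\beta_n$ are therefore
of the same order, and our results describe the possible growth of the UMD
constants.

\item
The exponent 2 is a convenience. UMD$^+$ and UMD$^-$ do not depend on
$p\in(1,\infty)$ \cite{Gar}. Inequality (A) for $D$ extends to all
$p\in(0,\infty)$ and all adapted sequences \cite{CV}. So $X_\alpha^*$ is a
superreflexive space of cotype 2 that has the decoupling property of \cite{CV}
and is not UMD.

\item
Let $Q$ be a homogeneous tetrahedral polynomial of degree $r$ in independent
centered variables. Applying (B) for $D$ repeatedly, each time conditionally on
the variables already decoupled, we bound the $L^2$-norm of the fully decoupled
polynomial by $B^{r-1}\|Q\|_2$. Theorem \ref{near} thus gives non-UMD spaces in
which the tetrahedral inequality of \cite[Note 2]{PMS} holds in $L^2$ with the
constant $b^{r-1}$, for any prescribed $b>1$.

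\item
By Proposition \ref{khin}, the coefficients of a homogeneous Rademacher
polynomial in $X_\alpha$ may be multiplied by arbitrary numbers of modulus at
most 1, at the cost of a constant depending on $\alpha$ and the degree. In
particular $X_\alpha$ has Pisier's contraction property. The failure of (A)
cannot be seen on homogeneous Rademacher polynomials of bounded degree.

\item
The martingale \eqref{example} shows that $X_\alpha$ has martingale type $p$ only
if $p\le1/(1-\alpha)$. So UMD$^+$ and type 2 together imply no fixed martingale
type $p>1$. In contrast, UMD$^+$ turns cotype $q$ into martingale cotype $q$.

\item
The space $X_\alpha\oplus X_\alpha^*$ satisfies (S), by Lemma \ref{stein}, and
both of its constants $A_n$ and $B_n$ are at least $c_\alpha n^{1/2-\alpha}$.
Hence the two bounds of Theorem \ref{upper} are sharp simultaneously.

\item
Two questions are left open here. Theorem \ref{upper} gives
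$\beta_n(X)=O(n^{1-\delta})$ under (S), and we do not know whether exponents
above $1/2$ occur. We also do not know whether $X$ must be UMD when both $X$ and
$X^*$ are UMD$^-$.
\end{enumerate}

\end{document}
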